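\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakh}{\mathfrak{h}}
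\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\bs}{\backslash}

\title[Superrigidity by differentiation]{Superrigidity by differentiation and arithmeticity of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Bader, Fisher, Miller, and Stover that a finite volume complex hyperbolic manifold with infinitely many maximal totally geodesic submanifolds of real dimension at least two is arithmetic. The new point is that a measurable map equivariant under a lattice and under a copy of $\SL_2(\R)$ can be differentiated, and that its derivative is a map of the same kind. This gives a superrigidity theorem valid for every simple target over a local field of characteristic zero. The compatibility conditions, the incidence geometry of chains, and the Hodge theory of the original proof are then not needed.
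\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M=\Gam\bs\bbB^n$ be a quotient of complex hyperbolic $n$-space by a lattice $\Gam<\PU(n,1)$, possibly with torsion. By a \emph{geodesic submanifold} of $M$ we mean a properly immersed, connected, totally geodesic subspace other than $M$ itself. It may be real or complex hyperbolic, and it is \emph{maximal} when no geodesic submanifold of greater dimension contains it. Our purpose is to give a short proof of the following theorem of Bader, Fisher, Miller, and Stover \cite[Thm.\ 1.1]{BFMS2}.

\begin{thm}[Arithmeticity]\label{thm:main}
Let $n\ge2$ and let $\Gam<\PU(n,1)$ be a lattice. If $\Gam\bs\bbB^n$ has infinitely many maximal geodesic submanifolds of real dimension at least $2$, then $\Gam$ is arithmetic.
\end{thm}

The same authors had earlier proved the real hyperbolic analogue \cite{BFMS1}, which Margulis and Mohammadi obtained independently for closed $3$-manifolds \cite{MM}. For complex submanifolds there are Hodge theoretic proofs by Baldi--Ullmo \cite{BU} and, with a quantitative bound, by Hu--Zhang \cite{HZ}. To our knowledge, the only previous proof of Theorem~\ref{thm:main} in full is the one in \cite{BFMS2}.

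That proof follows Margulis in reducing arithmeticity to superrigidity of the Galois conjugates of $\Gam$. The geodesic submanifolds supply an invariant measure on a projective bundle, and the difficulty is to get superrigidity from this measure. Three different arguments are used, according to the target group. The method of \cite{BFMS1} handles targets satisfying a condition called \emph{compatibility}, which has to be verified through the structure of parabolic subgroups. The target $\PU(n,1)$ is not compatible, and is treated using fiber products and Pozzetti's rigidity theorem for chains \cite{Pozzetti}. Complex places are excluded using local rigidity, toroidal compactifications, and the nonabelian Hodge theory of Simpson and Mochizuki \cite{Simpson,Mochizuki}. Compatibility is also a hypothesis in the recent extension of \cite{BFMS1} to infinite volume \cite{Miller}.

We keep the reduction and replace all three arguments by a single one, which proves the following.

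\begin{thm}[Superrigidity]\label{thm:SR}
Let $\Gam$ be a lattice in a connected almost simple Lie group $G$ with finite center, and let $S=\SL_2(\R)$ act on $G$ by right translations through a nontrivial continuous homomorphism $S\to G$. Let $k$ be a local field of characteristic zero, $\bfH$ a connected adjoint $k$-simple group, and $V$ an irreducible $k$-rational representation of $\bfH$ with $\dim V\ge2$. Suppose that $\rho:\Gam\to\bfH(k)$ is a homomorphism whose image is unbounded and Zariski dense, and that $\Gam\bs(G\times\bbP(V))$ carries an $S$-invariant probability measure lying over Haar measure on $\Gam\bs G$. Then $\rho$ is the restriction of a continuous homomorphism $G\to\bfH(k)$.
\end{thm}

For simple targets in characteristic zero, this is \cite[Thm.\ 1.6]{BFMS1} and \cite[Thm.\ 1.3]{BFMS2} with the conditions on the target removed.

\medskip

Here is the idea. The measure gives a nontrivial map from $G$ to an algebraic variety that is equivariant for $\Gam$ and $S$. Among such maps there is a universal one, $\phi$. Let $U<S$ be a unipotent one-parameter subgroup. By a classical argument of Margulis, $\phi$ is smooth along the centralizer of $U$, and hence along all $S$-conjugates of that centralizer. These directions span the Lie algebra of $G$, because an $S$-module is generated by its $U$-fixed vectors. So $\phi$, though only measurable, has a derivative $D\phi$. The derivative is again equivariant, so by universality it is a function of $\phi$. Thus $\phi$ solves an autonomous differential equation, and the flows of this equation provide the extension of $\rho$.

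The differentiation step is the contribution of this paper. The other ingredients are borrowed, and we include their short proofs. The universal map is the \emph{gate} of Bader and Furman \cite{BF}, a refinement of Zimmer's algebraic hull \cite{Zimmer}, and the use of centralizers goes back to \cite{Margulis}. The overall plan, and the arguments of \S\ref{ssec:maps} and \S\ref{sec:mainpf}, are adapted from \cite{BFMS1,BFMS2}. As in those papers, equidistribution comes from theorems of Ratner, Dani--Margulis, and Mozes--Shah. No result of \cite{BFMS1,BFMS2} is quoted in the proofs.

\medskip

We reach Theorem~\ref{thm:main} through the following statement. In the terminology of Baldi, Miller, Stover, and Ullmo, it says that \emph{rich} representations with simple target extend. They asked whether rich representations always extend, and proved that they do under additional hypotheses \cite[\S1.2]{BMSU}.

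\begin{cor}[Rich representations]\label{cor:rich}
Let $n\ge2$, let $\Gam<\PU(n,1)$ be a lattice, and let $Z_1,Z_2,\dots$ be distinct maximal geodesic submanifolds of $\Gam\bs\bbB^n$ of real dimension at least $2$. Let $\Delta_i<\Gam$ be the stabilizer of a lift of $Z_i$ to $\bbB^n$. With $k$ and $\bfH$ as in Theorem~\ref{thm:SR}, suppose that $\rho:\Gam\to\bfH(k)$ has unbounded, Zariski dense image and that no $\rho(\Delta_i)$ is Zariski dense. Then $\rho$ extends continuously to $\PU(n,1)$.
\end{cor}

Section~\ref{sec:prelim} collects background. In \S\ref{sec:prelimSR} we construct equivariant maps and gates, and we prove Theorem~\ref{thm:SR} in \S\ref{sec:SRpf}. Corollary~\ref{cor:rich} and Theorem~\ref{thm:main} are deduced in \S\ref{sec:mainpf}, and \S\ref{sec:final} comments on the real hyperbolic case.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ergodicity and algebraic actions}

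An identity between measurable maps on a group is understood to hold almost everywhere, for each fixed value of any other parameters. We use the following standard facts.

\begin{itemize}
\item[(F1)] (Howe--Moore \cite[Thm.\ 2.2.20]{Zimmer}.) In a unitary representation of a connected almost simple Lie group with finite center, a vector fixed by an unbounded subgroup is fixed by the whole group. In particular, an ergodic probability measure preserving action stays ergodic when restricted to an unbounded subgroup.

\item[(F2)] (\cite[Thms.\ 3.1.3 and 2.1.14]{Zimmer}.) Let $k$ be a local field of characteristic zero, and let a $k$-group $\mathbf A$ act $k$-algebraically on a variety $\mathbf Y$. The orbits of $\mathbf A(k)$ in $\mathbf Y(k)$ are locally closed. Hence each orbit is homeomorphic to the corresponding coset space, and the space of orbits is countably separated, so that an invariant measurable map to it from an ergodic space is essentially constant.

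\item[(F3)] (\cite[App.\ B]{Zimmer}.) A measurable homomorphism between locally compact second countable groups is continuous.
\end{itemize}

\subsection{Subspaces of $\bbB^n$ and subgroups of $\PU(n,1)$}\label{ssec:subspaces}

The material here is needed only in \S\ref{sec:mainpf}. Put $G=\PU(n,1)$, and let $p:\bbB^n\to M=\Gam\bs\bbB^n$ be the projection. A \emph{subspace} of $\bbB^n$ is a complete connected totally geodesic submanifold of real dimension at least $2$. Every subspace $P$ is a real or complex hyperbolic space, and there are finitely many up to the action of $G$ \cite[\S3.1]{Goldman}. The stabilizer $N$ of $P$ has a normal subgroup $W$, the image of a copy of $\SO_0(m,1)$ or $\SU(m,1)$, that is transitive on $P$. The group $W$ is connected, noncompact, almost simple, and generated by unipotent one-parameter subgroups, and it receives a nontrivial homomorphism from $\SL_2(\R)$.

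The geodesic submanifolds of real dimension at least $2$ are the sets $p(gP)$, with $P\neq\bbB^n$, for which the $\Gam$-translates of $gP$ form a locally finite family. This condition implies that $\Gam gN$ is closed in $G$.

\begin{lemma}\label{lem:subgroups}
Let $P$ and $W$ be as above, and let $R\neq G$ be a closed subgroup containing $W$. There is a subspace $P_R\ne\bbB^n$ such that:
\begin{enumerate}
\item if $gWg^{-1}\subseteq R$, then $gP\subseteq P_R$;
\item if $\Gam gR$ is closed in $G$, then $p(gP_R)$ is a geodesic submanifold.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\frakr$ be the Lie algebra of $R$. If $\frakr$ were not reductive, then $[\frakr,\operatorname{rad}\frakr]$ would generate a nontrivial normal unipotent subgroup of $R$. Its unique fixed point on $\partial\bbB^n$ would be fixed by $R$, whereas $W$ fixes no boundary point. So $\frakr$ is reductive, and it has exactly one noncompact simple ideal $\frakr^+$ because $G$ has real rank one. The corresponding connected group $R^+$ is normal in $R$ and contains every conjugate of $W$ that lies in $R$.

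By Mostow's theorem \cite{Mostow}, the semisimple subalgebra $\frakr^+$ is compatible with some Cartan decomposition $\frakg=\mathfrak k\oplus\mathfrak p$. Therefore $R^+$ has a totally geodesic orbit $P_R$, with tangent space $\frakr^+\cap\mathfrak p$. Since $\mathfrak p$ generates $\frakg$ and $R\ne G$, we have $P_R\ne\bbB^n$. The ideal boundary of $P_R$ is the limit set of $R^+$. It is therefore $R$-invariant, and it contains the limit set $g\,\partial P$ of any $gWg^{-1}\subseteq R$. A subspace is the union of the geodesics with both ends on its boundary, so $P_R$ is $R$-invariant and (1) holds.

In (2), the set $\Gam gR/R\subset G/R$ is closed, countable, and homogeneous, hence discrete by Baire's theorem. Since $R$ is transitive on $P_R$, the cosets $xR$ for which $xP_R$ meets a given compact set form a compact subset of $G/R$. Only finitely many of them lie in $\Gam gR/R$.
\end{proof}

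\section{Preliminaries for the proof of Theorem~\ref{thm:SR}}\label{sec:prelimSR}

In this section and the next, the notation and hypotheses are those of Theorem~\ref{thm:SR}. We write $H=\bfH(k)$, and call a measurable map $\phi$ from $G$ to an $H$-space \emph{equivariant} if $\phi(\gam g)=\rho(\gam)\phi(g)$ for all $\gam\in\Gam$. Let $U=\{u_t\}$ be the upper unipotent subgroup of $S$. By (F1), both $U$ and $S$ act ergodically on $\Gam\bs G$.

\subsection{Existence of equivariant maps}\label{ssec:maps}

We first pass from a measure to a map, as in \cite[Prop.\ 4.1]{BFMS1}. The argument rests on Furstenberg's lemma on projective measures \cite{Furstenberg}.

\begin{prop}\label{prop:map}
There are a $k$-rational representation $V'$ of $\bfH$ and an $S$-invariant equivariant map $\phi_0:G\to\bbP(V')$ whose values are not fixed points of $H$.
\end{prop}

\begin{proof}
Disintegrating the given measure, we obtain an $S$-invariant equivariant map $g\mapsto\nu_g$ from $G$ to the probability measures on $\bbP(V)$. Let $d$ be the least dimension of a linear subspace $E\subseteq V$ with $\nu_g(\bbP(E))>0$. By ergodicity, $d$ is essentially independent of $g$.

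Suppose that $d<\dim V$. Distinct $d$-dimensional subspaces meet in a $\nu_g$-null set, so there are finitely many of them of largest mass, say $E_1,\dots,E_r$. The number $r$ is also essentially constant. Let $\phi_0(g)\in\bbP(\Sym^r\bigwedge^dV)$ be the product of the Pl\"ucker vectors of the $E_j$. This map is $S$-invariant and equivariant, and it is measurable because $\nu(\bbP(E))$ is upper semicontinuous in $(\nu,E)$. If $H$ fixed $\phi_0(g)$, then by unique factorization it would permute the $E_j$. That is impossible, since $\bfH$ is connected and $V$ is irreducible.

It remains to exclude the case $d=\dim V$, in which almost every $\nu_g$ gives mass zero to all proper subspaces. Choose a weak-$*$ compact set $\Omega$ of measures with this property that contains $\nu_g$ for a set of $g$ of positive measure. After replacing $\Omega$ by its translates under a compact neighborhood of the identity in $H$, we may assume that
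\[
B=\{(g,h)\in G\times H : h^{-1}\nu_g\in\Omega\}
\]
has positive Haar measure.

We claim that $K=\{h\in H: h\Omega\cap\Omega\ne\emptyset\}$ is bounded. Otherwise there are $h_j\to\infty$ and $m_j\in\Omega$ with $h_jm_j\in\Omega$. The map $H\to\PGL(V)$ is proper, as $\bfH$ is adjoint and $k$-simple. So along a subsequence, scalar multiples of the $h_j$ converge to a singular endomorphism $b\neq0$, and $m_j\to m\in\Omega$. Since $m(\bbP(\ker b))=0$, we get $h_jm_j\to b_*m$. This limit is carried by $\bbP(bV)$, so it is not in $\Omega$, a contradiction.

Each slice of $B$ over a point of $G$ lies in a left translate of $K$. The set $B$ is invariant under $\Gam$ and $S$, so its indicator function is an $S$-fixed vector in $L^2(\Gam\bs(G\times H))$. By (F1) it is fixed by $G$. Up to null sets, then, $B=G\times B_0$ for a bounded $\rho(\Gam)$-invariant set $B_0\subset H$ of positive measure. This gives $\rho(\Gam)\subseteq B_0B_0^{-1}$, contrary to the unboundedness of $\rho(\Gam)$.
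\end{proof}

\subsection{Algebraic representations}\label{ssec:gates}

What follows is the part of the theory of Bader and Furman \cite{BF} that we need. Put $k_0=\R$ if $k$ is archimedean, and $k_0=k$ otherwise. By restriction of scalars we regard $H$ and $\bbP(V')$ as sets of $k_0$-points.

\begin{defn}
A \emph{target} is the set $Y$ of $k_0$-points of a smooth $k_0$-variety, with an algebraic left action of $H$ and a commuting right action of $S$. The action of $S$ is required to be algebraic if $k_0=\R$, and trivial otherwise. For $T=U$ or $T=S$, a \emph{$T$-map} is an equivariant map $\phi$ from $G$ to a target such that $\phi(gt)=\phi(g)t$ for all $t\in T$.
\end{defn}

For instance, $\phi_0$ is an $S$-map, with $S$ acting trivially on $\bbP(V')$. Every $S$-map is a $U$-map, and a pair of $T$-maps is a $T$-map to the product of the targets. An \emph{$H$-map} between $H$-spaces is one that commutes with $H$.

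\begin{lemma}\label{lem:orbit}
A $T$-map $\phi$ takes almost all of its values in a single $H$-orbit, and this orbit is preserved by $T$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, and for the first we may take $T=U$. By (F2) and ergodicity, $\phi$ takes almost all of its values in one orbit $HyU$ of $H\times U$. If $k_0\ne\R$, we are done. If $k_0=\R$, the stabilizer of $y$ in $H\times U$ is real algebraic and so has finitely many components. Its projection to $U\cong\R$ is therefore either $U$ or trivial. In the first case $HyU=Hy$. In the second case the condition $\phi(g)\in Hyu_{f(g)}$ defines a measurable function $f:\Gam\bs G\to\R$ with $f(xu_t)=f(x)+t$. It would send Haar measure to a translation invariant probability measure on $\R$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:gate}
There is a $T$-map $\phi_T$, with values in an $H$-orbit $O_T$, such that every $T$-map $\phi:G\to Y$ equals $q\circ\phi_T$ for a unique $H$-map $q:O_T\to Y$.
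\end{lemma}

\begin{proof}
Consider the stabilizers in $H$ of the points of all orbits that arise in Lemma~\ref{lem:orbit}. They are Zariski closed in $H$, so there is a minimal one. Let $\phi_T:G\to O_T$ be a $T$-map whose orbit has this stabilizer. Given $\phi$, the pair $(\phi_T,\phi)$ takes its values in an orbit $O\subseteq O_T\times Y$. By minimality the projection $O\to O_T$ is bijective, so $O$ is the graph of the required map $q$. Uniqueness holds because an $H$-map on an orbit is determined by one value.
\end{proof}

We call $\phi_T$ the \emph{$T$-gate}. For an orbit $O\cong H/L$, let $\Aut(O)\cong N_H(L)/L$ be its group of bijective $H$-maps, acting freely on the right. If $k_0=\R$, this is a Lie group acting smoothly, and $H$-maps between orbits are smooth. Otherwise $\Aut(O)$ is totally disconnected.

\begin{lemma}\label{lem:hom}
Let $\phi:G\to O$ be measurable and let $R\le G$ be a closed subgroup. Suppose that for each $r\in R$ there is $\tau(r)\in\Aut(O)$ with $\phi(gr)=\phi(g)\tau(r)$. Then $\tau$ is a continuous homomorphism.
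\end{lemma}

\begin{proof}
Since $\Aut(O)$ acts freely, $\tau(r)$ is unique and $\tau$ is a homomorphism. For open $A\subseteq\Aut(O)$, we have $\tau(r)\in A$ exactly when $(\phi(g),\phi(gr))$ lies in the Borel set $\{(y,ya):y\in O,\ a\in A\}$ for almost every $g$. So $\tau$ is measurable by Fubini's theorem, and (F3) applies.
\end{proof}

Let $C$ be the identity component of the centralizer of $U$ in $G$. Its Lie algebra $\frakc$ is the space of $U$-fixed vectors in $\frakg$. The next lemma is Margulis's centralizer argument.

\begin{lemma}\label{lem:centralizer}
There is a continuous homomorphism $\tau_U:C\to\Aut(O_U)$ with $\phi_U(gc)=\phi_U(g)\tau_U(c)$ for all $c\in C$.
\end{lemma}

\begin{proof}
As $c$ commutes with $U$, the map $g\mapsto\phi_U(gc)$ is a $U$-map. By Lemma~\ref{lem:gate}, it is obtained from $\phi_U$ by a unique $H$-map $\tau_U(c):O_U\to O_U$. Uniqueness shows that $\tau_U(c^{-1})$ is inverse to $\tau_U(c)$. Now apply Lemma~\ref{lem:hom}.
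\end{proof}

\subsection{Derivatives in measure}\label{ssec:derivatives}

Let $L^0$ be the space of measurable maps $G\to\R^m$, with the topology of convergence in measure on compact sets. For $f\in L^0$ and $x\in G$, put $f^x(g)=f(gx)$. Right translations preserve Haar measure and continuous maps are dense in $L^0$, so $(x,f)\mapsto f^x$ is jointly continuous. For $X\in\frakg$, define
\[
\partial_Xf=\lim_{t\to0}\frac{f^{\exp tX}-f}{t}
\]
when this limit exists in $L^0$. For classical derivatives, the existence of partial derivatives does not give a linear total derivative. For derivatives in measure it does. This is an easy relative of Stepanov's theorem on approximate differentiability \cite[3.1.4]{Federer}.

\begin{lemma}\label{lem:linear}
Let $X_1,\dots,X_d$ be a basis of $\frakg$, and suppose that every $\partial_{X_j}f$ exists. Then for $X=\sum a_jX_j$, the derivative $\partial_Xf$ exists and equals $\sum a_j\partial_{X_j}f$.
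\end{lemma}

\begin{proof}
For small $t$ we can write $\exp tX=\exp(t_1X_1)\cdots\exp(t_dX_d)$, where $t_j/t\to a_j$ as $t\to0$. Let $x_j$ be the product of the first $j$ factors, with $x_0=e$. Put $Q_j(t)=(f^{\exp tX_j}-f)/t$ for $t\ne0$, and $Q_j(0)=\partial_{X_j}f$. Then
\[
\frac{f^{\exp tX}-f}{t}=\sum_{j=1}^d\frac{f^{x_j}-f^{x_{j-1}}}{t}=\sum_{j=1}^d\frac{t_j}{t}\,Q_j(t_j)^{x_{j-1}}.
\]
As $t\to0$ we have $Q_j(t_j)\to\partial_{X_j}f$ and $x_{j-1}\to e$, so the lemma follows from joint continuity.
\end{proof}

\section{The proof of Theorem~\ref{thm:SR}}\label{sec:SRpf}

Write $\phi:G\to O\subseteq Y$ for the $S$-gate. We begin by stating the key proposition and deducing the theorem from it.

\begin{prop}\label{prop:key}
For every $x\in G$ there is $\tau(x)\in\Aut(O)$ such that $\phi(gx)=\phi(g)\tau(x)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:SR} given Proposition~\ref{prop:key}]
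By Lemma~\ref{lem:hom}, $\tau$ is a continuous homomorphism. The map $g\mapsto\phi(g)\tau(g)^{-1}$ is invariant under all right translations, so it is essentially equal to a constant $y_0\in O$. Equivariance of $\phi$ now reads
\begin{equation}\label{eq:extend}
\rho(\gam)y_0=y_0\tau(\gam)\qquad(\gam\in\Gam).
\end{equation}
Let $L$ be the stabilizer of $y_0$ in $H$. Comparing the stabilizers of the two sides of \eqref{eq:extend} shows that $\rho(\Gam)$ normalizes $L$. Hence the Zariski closure of $L$ over $k$ is a normal $k$-subgroup of $\bfH$.

The map of Proposition~\ref{prop:map} factors as $\phi_0=q_0\circ\phi$ for an $H$-map $q_0$. So $L$ fixes the point $q_0(y_0)\in\bbP(V')$, which $H$ does not fix. The Zariski closure of $L$ is thus a proper normal $k$-subgroup, and it is trivial because $\bfH$ is adjoint and $k$-simple. Therefore $h\mapsto hy_0$ identifies $O$ with $H$, and $\Aut(O)$ with $H$ acting by right translations. Under this identification, \eqref{eq:extend} says that $\tau$ extends $\rho$.
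\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The elements $x$ for which $\tau(x)$ exists form a subgroup $G_0$ of $G$. It contains the image of $S$, since $\phi$ is an $S$-map. Every irreducible $S$-submodule of $\frakg$ has a nonzero $U$-fixed vector, so the set
\[
\Sigma=\{\Ad(s)X: s\in S,\ X\in\frakc\}
\]
spans $\frakg$. Consequently $\exp\frakc$ and the image of $S$ generate $G$, and it suffices to show that $\exp\frakc\subseteq G_0$.

Since $\phi$ is also a $U$-map, we have $\phi=\pi\circ\phi_U$ for an $H$-map $\pi:O_U\to O$. By Lemma~\ref{lem:centralizer},
\begin{equation}\label{eq:curve}
\phi(g\exp tX)=\pi\bigl(\phi_U(g)\,\tau_U(\exp tX)\bigr)\qquad(X\in\frakc,\ t\in\R).
\end{equation}
If $k$ is nonarchimedean, then $\tau_U$ is trivial because $C$ is connected, and we are done. So assume that $k_0=\R$. For $X\in\frakc$, the maps $\tau_U(\exp tX)$ form a smooth flow on $O_U$, generated by an $H$-invariant vector field $\eta_X$. We must show that this flow descends to $O$.

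\medskip
\noindent\emph{Step 1: $\phi$ has a derivative.}
Embed the manifold $O$ smoothly in some $\R^m$, so that $\phi\in L^0$. For $X\in\frakc$, Equation~\eqref{eq:curve} provides smooth curves $\alpha_g:\R\to O$ such that, for each $t$,
\[
\phi(g\exp tX)=\alpha_g(t)\quad\text{for almost every }g.
\]
If such curves exist for $X$, then they exist for $\Ad(s^{-1})X$ for every $s\in S$, because
\begin{equation}\label{eq:conj}
\phi\bigl(gs\exp(t\Ad(s^{-1})X)\bigr)=\phi(g\exp(tX)s)=\alpha_g(t)s.
\end{equation}
So they exist for all $X\in\Sigma$. Along any sequence $t\to0$, the difference quotients of $\phi$ in such a direction converge almost everywhere to $\alpha_g'(0)$. Thus $\partial_X\phi$ exists for $X\in\Sigma$, and $\partial_X\phi(g)=\alpha_g'(0)\in T_{\phi(g)}O$.

Choose a basis of $\frakg$ inside $\Sigma$. Lemma~\ref{lem:linear} then gives linear maps
\[
D\phi(g):\frakg\to T_{\phi(g)}O,
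\]
depending measurably on $g$, with $D\phi(g)X=\partial_X\phi(g)$ for every $X\in\frakg$.

\medskip
\noindent\emph{Step 2: the derivative is an $S$-map.}
Let $H$ and $S$ act on tangent vectors to $Y$ by their differentials. For $X\in\Sigma$, differentiating the identity $\phi(\gam g\exp tX)=\rho(\gam)\alpha_g(t)$ and Equation~\eqref{eq:conj} gives
\begin{equation}\label{eq:Dequiv}
D\phi(\gam g)X=\rho(\gam)\bigl(D\phi(g)X\bigr),\qquad
D\phi(gs)X=\bigl(D\phi(g)\Ad(s)X\bigr)s.
\end{equation}
By linearity these hold for all $X\in\frakg$.

Let $Y'$ be the set of pairs $(y,\lambda)$ with $y\in Y$ and $\lambda:\frakg\to T_yY$ linear. It is the set of real points of a smooth variety, namely a fiber power of the tangent bundle. The formulas
\[
(h\lambda)(X)=h\bigl(\lambda(X)\bigr),\qquad(\lambda s)(X)=\lambda\bigl(\Ad(s)X\bigr)s
\]
define commuting algebraic actions of $H$ and $S$, so $Y'$ is a target. Equation~\eqref{eq:Dequiv} says exactly that $(\phi,D\phi):G\to Y'$ is an $S$-map.

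\medskip
\noindent\emph{Step 3: integration.}
Since $\phi$ is the $S$-gate, $(\phi,D\phi)=q\circ\phi$ for an $H$-map $q:O\to Y'$. Then $q(y)$ is a linear map $\frakg\to T_yO$ for some $y\in O$, and hence for all $y$ by equivariance. So for $X\in\frakc$, the formula $\xi_X(y)=q(y)X$ defines an $H$-invariant vector field on $O$ with
\[
\partial_X\phi(g)=\xi_X(\phi(g)).
\]
An invariant vector field on a homogeneous space is smooth and complete, and its flow commutes with the group. Let $\theta_X(t)\in\Aut(O)$ be the flow of $\xi_X$.

Differentiating \eqref{eq:curve} at $t=0$ shows that $d\pi(\eta_X(z))=\xi_X(\pi(z))$ at $z=\phi_U(g)$, for almost every $g$. By equivariance this holds at every $z\in O_U$. Hence $\pi$ carries the flow of $\eta_X$ to the flow of $\xi_X$, and \eqref{eq:curve} becomes
\[
\phi(g\exp tX)=\phi(g)\,\theta_X(t).
\]
Thus $\exp\frakc\subseteq G_0$, as required.
\end{proof}

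\section{The proof of Theorem~\ref{thm:main}}\label{sec:mainpf}

We return to $G=\PU(n,1)$ and the notation of \S\ref{ssec:subspaces}. Let $Z_1,Z_2,\dots$ be distinct maximal geodesic submanifolds of $M$ of real dimension at least $2$. Passing to a subsequence, we may assume that their chosen lifts are translates $h_iP$ of one subspace $P\ne\bbB^n$. Let $W\trianglelefteq N$ be the groups attached to $P$, so that $\Delta_i=\Gam\cap h_iNh_i^{-1}$. Fix a nontrivial homomorphism $S=\SL_2(\R)\to W$, and keep the notation $U=\{u_t\}$.

\subsection{Equidistribution on $\Gam\bs G$}\label{ssec:equi}

We use three theorems on unipotent flows.

\begin{itemize}
\item[(R)] (Ratner \cite{Ratner}.) The closure of each $W$-orbit in $\Gam\bs G$ is homogeneous of finite volume. In particular, it carries a $W$-invariant probability measure.

\item[(DM)] (Dani--Margulis \cite[Thm.\ 6.1]{DM}.) For each compact $F\subseteq\Gam\bs G$ and $\epsilon>0$ there is a compact $F'$ with the following property. For all $x\in F$ and $t_0>0$, the set of $t\in[0,t_0]$ with $xu_t\in F'$ has length at least $(1-\epsilon)t_0$.

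\item[(MS)] (Mozes--Shah \cite[Thm.\ 1.1]{MS}.) Let $\mu_i$ be ergodic $U$-invariant probability measures on $\Gam\bs G$ converging to a probability measure $\mu$. Let $R$ be the stabilizer of $\mu$ in $G$, and let $x\in\supp\mu$. Then $\supp\mu=xR$. If $g_i\to e$, and $xg_i\in\supp\mu_i$ has $U$-orbit equidistributed for $\mu_i$, then $\supp\mu_i\subseteq xRg_i$ for all large $i$.
\end{itemize}

\begin{prop}\label{prop:equi}
After passing to a subsequence, there are $W$-invariant probability measures $\mu_i$, supported on $\Gam\bs\Gam h_iN$, that converge to Haar measure on $\Gam\bs G$.
\end{prop}

\begin{proof}
The set $\Gam\bs\Gam h_iN$ is closed, so by (R) it carries a $W$-invariant probability measure. Let $\mu_i$ be a $W$-ergodic component of this measure. By (F1), $\mu_i$ is also $U$-ergodic. Fix $o\in P$. The proper map $\Gam g\mapsto p(go)$ from $\Gam\bs G$ to $M$ sends $\supp\mu_i$ onto $Z_i$, because $W$ is transitive on $P$.

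There is a compact subset of $M$ whose complement lifts to a disjoint union of horoballs \cite{GR}. No horoball contains a complete geodesic, so this compact set meets every $Z_i$. Hence there is a compact $F\subseteq\Gam\bs G$ with $\mu_i(F)>0$ for all $i$. Applying (DM) to a point of $F$ that is generic for $\mu_i$ gives $\mu_i(F')\ge1-\epsilon$ for all $i$. So a subsequence of the $\mu_i$ converges to a $W$-invariant probability measure $\mu$.

Suppose that the stabilizer $R$ of $\mu$ is not $G$, and fix $x=\Gam g\in\supp\mu$. Points with equidistributed $U$-orbit are dense in $\supp\mu_i$, so we can choose $g_i\to e$ as in (MS). For large $i$ we get
\[
xg_iW\subseteq\supp\mu_i\subseteq xRg_i.
\]
The image of the connected set $gg_iWg_i^{-1}$ in $G/R$ therefore lies in the countable set $\Gam gR/R$, which forces $g_iWg_i^{-1}\subseteq R$. By Lemma~\ref{lem:subgroups}, $g_iP\subseteq P_R$ and $p(gP_R)$ is a geodesic submanifold. Since $gg_i\in\Gam h_iN$, we have
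\[
Z_i=p(gg_iP)\subseteq p(gP_R).
\]
Maximality of $Z_i$ gives $\dim P=\dim P_R$, so $g_iP=P_R$. Then $Z_i=p(gP_R)$ for all large $i$, although the $Z_i$ are distinct. Hence $R=G$.
\end{proof}

\subsection{The proof of Corollary~\ref{cor:rich}}

Let $\frakh$ be the Lie algebra of $\bfH$ over $k$, and fix a decomposition of the exterior algebra $\bigwedge\frakh$ into irreducible summands. We claim that each $\rho(\Delta_i)$ has a finite orbit in $\bbP(V)$ for some summand $V$ with $\dim V\ge2$. This is clear if $\rho(\Delta_i)$ is finite. Otherwise, the Lie algebra of its Zariski closure is a nonzero proper subspace of $\frakh$. The corresponding line in $\bigwedge\frakh$ is preserved by $\rho(\Delta_i)$ but not by $H$. As $H$ acts trivially on the one-dimensional summands, this line has nonzero projection to a larger summand, and the claim follows.

After passing to a subsequence, $V$ is independent of $i$ and each $\rho(\Delta_i)$ preserves a probability measure $m_i$ on $\bbP(V)$. Consider the bundle
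\[
\Gam\bs(G\times\bbP(V))\longrightarrow\Gam\bs G.
\]
On the fiber over $\Gam h_iw$, for $w\in N$, place the image of the measure $m_i$ on $\{h_iw\}\times\bbP(V)$. This depends only on the point $\Gam h_iw$, because $m_i$ is $\rho(\Delta_i)$-invariant. Integrating these measures against the $\mu_i$ of Proposition~\ref{prop:equi} gives a $W$-invariant probability measure $\nu_i$ lying over $\mu_i$. The fibers are compact, so a subsequence of the $\nu_i$ converges to a $W$-invariant probability measure lying over Haar measure. Theorem~\ref{thm:SR} now shows that $\rho$ extends. \qed

\subsection{The proof of Theorem~\ref{thm:main}}\label{ssec:mainpf}

What remains is Margulis's deduction of arithmeticity from superrigidity; compare \cite[\S6.1]{Zimmer}. The lattice $\Gam$ is finitely generated, and it is Zariski dense by Borel's density theorem. Let $\ell\subset\R$ be the field generated by the numbers $\Tr\Ad(\gam)$ for $\gam\in\Gam$. It is finitely generated, being contained in the field generated by the matrix entries of a finite generating set. By Vinberg's theorem \cite{Vinberg} (see also \cite[\S12.2]{DelMos}), there is a connected, adjoint, absolutely simple $\ell$-group $\bfG$ with $\bfG(\R)^\circ=G$ and $\Gam\subseteq\bfG(\ell)$.

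An embedding $\sigma$ of $\ell$ into a local field $k$ gives a $k$-group $\bfG^\sigma$ and a homomorphism $\rho_\sigma:\Gam\to\bfG^\sigma(k)$. We claim:
\begin{itemize}
\item[$(*)$] the group $\rho_\sigma(\Gam)$ is bounded, unless $k$ is archimedean and $\sigma$ is the inclusion $\ell\subset\R\subseteq k$.
\end{itemize}

Each $\Delta_i$ normalizes the Lie algebra of $h_iWh_i^{-1}$, which is not an ideal of $\frakg$, so $\Delta_i$ is not Zariski dense in $\bfG$. Zariski closures commute with extension of the ground field. Hence $\rho_\sigma(\Gam)$ is Zariski dense in $\bfG^\sigma$ and no $\rho_\sigma(\Delta_i)$ is. If $\rho_\sigma(\Gam)$ is unbounded, Corollary~\ref{cor:rich} extends $\rho_\sigma$ to a nontrivial continuous homomorphism on $G$. Since $G$ is connected, $k$ is archimedean. The differential of the extension induces a nonzero homomorphism from $\frakg\otimes_\R\C$ to the complex Lie algebra of $\bfG^\sigma$. These are simple of the same dimension, so it is an isomorphism, and it intertwines $\Ad(\gam)$ with $\Ad(\rho_\sigma(\gam))$. Therefore $\sigma(\Tr\Ad(\gam))=\Tr\Ad(\gam)$ for all $\gam$, which proves $(*)$.

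Suppose that some $\Tr\Ad(\gam)$ were transcendental. Since $\Q_2$ has infinite transcendence degree, we could embed $\ell$ in a finite extension of $\Q_2$ so that this trace had absolute value greater than $1$. Then $\Ad(\rho_\sigma(\gam))$ would have an eigenvalue of absolute value greater than $1$, contradicting $(*)$. So $\ell$ is a number field.

Fix a faithful $\ell$-representation of $\bfG$. As $\Gam$ is finitely generated, it is integral at all but finitely many finite places of $\ell$. By $(*)$ it is bounded at the remaining finite places. Hence $\Gam\cap\bfG(\calO_\ell)$ has finite index in $\Gam$.

Finally, let $\sigma:\ell\to\C$ be an embedding other than the inclusion. By $(*)$, the eigenvalues of each $\Ad(\rho_\sigma(\gam))$ have modulus one. They are permuted by inversion, since the Killing form is preserved, so their sum is real. Thus $\sigma(\ell)\subset\R$. The closure of $\rho_\sigma(\Gam)$ in $\bfG^\sigma(\R)$ is compact and Zariski dense, and compact real linear groups are algebraic, so $\bfG^\sigma(\R)$ is compact.

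By the theorem of Borel and Harish-Chandra, $G\cap\bfG(\calO_\ell)$ is then an arithmetic lattice in $G$. It contains a finite index subgroup of the lattice $\Gam$, so the two are commensurable and $\Gam$ is arithmetic. \qed

\section{Final comments}\label{sec:final}

The complex structure of $\bbB^n$ was never used, and real and complex geodesic submanifolds were not treated separately. The arguments of \S\ref{ssec:subspaces} and the proof of Corollary~\ref{cor:rich} apply without change to lattices in $\SO_0(n,1)$ for $n\ge3$. The deduction in \S\ref{ssec:mainpf} asks in addition that the group be absolutely simple. So for $n\ge4$ the same proof also gives the real hyperbolic theorem of \cite{BFMS1}.

We close by indicating why compatibility disappears. In \cite{BFMS1,BFMS2} it is used to force the $U$-gate to have trivial stabilizer, after which one passes from a parabolic subgroup to all of $G$ with a Weyl element. Here the $U$-gate serves only to prove regularity, and nothing needs to be known about its stabilizer. The stabilizer that is shown to be trivial is that of the $S$-gate, and the reason is that the class of $S$-maps is closed under differentiation.

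\end{document}
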